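\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\Sk}{\mathcal S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Cl}{\mathscr C}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Vector-valued Almost Sure Invariance Principles With Polylogarithmic Error For Martingales And Frozen Random Media}
\author{Claude}
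\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Brownian approximations of processes which have no independent or regenerative structure. A sequence of bounded random vectors is shown to satisfy the almost sure invariance principle with a polylogarithmic error if its sums over windows of length $\ell$ have bounded conditional means, and conditional covariances within $O(\sqrt\ell)$ of deterministic nondegenerate ones. For martingales with bounded increments and constant conditional covariance we obtain the Koml\'os--Major--Tusn\'ady error $O(\log n)$. We give applications to non-stationary dynamical systems and to dynamics in frozen random media. In particular, simple random walk on a supercritical percolation cluster in $\Z^d$, $d\ge2$, stays within a polylogarithmic distance of a Brownian motion. The best earlier bound known to us is $n^{1/3+o(1)}$.
\end{abstract}

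\tableofcontents

\section{Introduction}

Disorder can enter a chaotic system through time or through space. In a non-stationary or random dynamical system, the map applied at time $k$ is chosen without regard to the orbit. In a frozen random medium, the map depends on the place the particle has reached. The particle then meets the same disorder repeatedly, and its displacements keep a long memory.

In both situations one wants to know how close the motion is to a Brownian motion. A sequence $(X_k)$ satisfies a vector-valued almost sure invariance principle (VASIP) if $\sum_{k\le n}X_k$ is almost surely close to a sum of independent Gaussian vectors. For bounded i.i.d.\ summands the best error is $O(\log n)$, by the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT} and its vector form \cite{Za}.

Our starting point is the paper of Su \cite{Su}. It derives a VASIP from estimates on the conditional mean and the conditional covariance of block sums, and applies it to non-stationary and random systems. When the variance grows linearly the error is $o(n^{1/2-\epsilon})$ for a small $\epsilon$, and the problem of a better rate is left open there.

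We show that these two conditional moments, when controlled uniformly, already give a polylogarithmic error. This is the purely probabilistic Theorem \ref{thm:prob}. It assumes no mixing, and it allows an error of order $\sqrt\ell$ in the conditional covariance of $\ell$ consecutive terms. That tolerance is what a planar random medium requires: in time $\ell$ a particle spreads over about $\ell$ sites, and an average over $\ell$ sites fluctuates by $\ell^{-1/2}$.

Our results compare with earlier ones as follows.
\begin{enumerate}
\item Under hypotheses on conditional moments, as in \cite{Eb,CM,Su}, we know of no published error below $n^{1/4}$. This is the limit of the Skorokhod embedding \cite{Ki}, and the spectral methods of \cite{Go,DH} stop at the same exponent. Theorem \ref{thm:seq} gives $O(\log^6n)$. Theorem \ref{thm:mart} gives the optimal $O(\log n)$ for martingales with bounded increments and constant conditional covariance.
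\item Errors below $n^{1/4}$ were obtained for dependent sequences in \cite{BLW,MR,CDKM}. Those proofs extract independent blocks from a Bernoulli shift or from regeneration times. We use no such representation.
\item The quenched invariance principle on percolation clusters is due to \cite{SS,BB,MP}. Biskup \cite{Bi} asked how closely the walk can be coupled with its Brownian limit. Gu, Su and Xu \cite{GSX} obtained a mean maximal distance $n^{1/3+o(1)}$ up to time $n$. Theorem \ref{thm:frozen} gives a power of $\log n$, which answers the question up to the value of that power.
\end{enumerate}

The proof interpolates between a Gaussian path and the given one. At stage $t$ the past is the true past, and the future is Gaussian with the true conditional covariances. Revealing one more increment does not change the first two moments of the future. We show that it can be done while moving the path at time $t+\ell$ by only about $1/\ell$, and these displacements add up to a logarithm.

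Several ingredients are borrowed. Lindeberg's replacement with a Gaussian future was used for the distribution of a martingale at a single time by Bolthausen \cite{Bo}. Coupling from coarse to fine scales is the idea of \cite{KMT}, and Gaussian summands serve as smoothing in \cite{Sa,Za}. The coupling in Section \ref{sec:five} is a form of stochastic localization; compare \cite{EMZ}. Section \ref{sec:six} rests on Dario's corrector estimate \cite{Da}. It also uses the approximate additivity of energies, as in \cite{AKM}, and an entropy bound, as in \cite{BDKY}. Related estimates on percolation clusters appear in \cite{DG}.

Section \ref{sec:two} contains the definitions and the main theorems, and Section \ref{sec:three} two applications. Theorem \ref{thm:prob} is proved in Section \ref{sec:four}, the main theorems in Sections \ref{sec:five} and \ref{sec:six}, and the corollaries in Section \ref{sec:seven}.

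\section{Definitions, Notations, Main Theorems}\label{sec:two}

\begin{definition}[Frozen random dynamical systems]\label{def:frozen}
Let $d\ge2$ and $a_*\in(0,1]$. An environment $\omega$ is a family of i.i.d.\ conductances $a(x,y)=a(y,x)\in\{0\}\cup[a_*,1]$ on the nearest-neighbour edges of $\Z^d$; we put $a(x,y)=0$ for other pairs. An edge is open if its conductance is positive. We assume that the probability of being open exceeds the critical value for bond percolation, and write $\Cl$ for the infinite open cluster.

Let either $\pi(x)=\sum_ya(x,y)$ for all $x$, or $\pi\equiv2d$. For $x\in\Cl$ set
\[
p(x,y)=a(x,y)/\pi(x)\quad(y\ne x),\qquad p(x,x)=1-\sum_{y\ne x}p(x,y),
\]
and cut $[0,1)$ into half-open intervals $I_{x,y}$ of lengths $p(x,y)$. Define $T_\omega$ on $\Cl\times[0,1)^2$ as follows: it maps $\{x\}\times I_{x,y}\times[0,1)$ onto $\{y\}\times[0,1)\times I_{y,x}$, and is increasing and affine in each of the last two coordinates.
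\end{definition}

The map $T_\omega$ preserves $\pi(x)\,du\,dv$. It is a disordered version of the multibaker map \cite{Ga}, and a deterministic walk in a random environment in the spirit of \cite{AL}. Choose the initial point uniformly in $\{x\}\times[0,1)^2$, and let $z_n\in\Cl$ be the first coordinate of its $n$-th image. Then $(z_n)$ is the Markov chain with kernel $p$ started at $x$. If $a\in\{0,1\}$ and $\pi(x)=\sum_ya(x,y)$, it is simple random walk on $\Cl$.

\begin{notation}
We use the Euclidean norm $|\cdot|$ for vectors and matrices, and put $S_{s,t}=\sum_{s<k\le t}X_k$. The matrices $\Sigma_k$ are deterministic and symmetric, with $\Lambda^{-1}I\le\Sigma_k\le\Lambda I$ for some $\Lambda\ge1$, and $\Gamma(s,t)=\sum_{s<k\le t}\Sigma_k$. We treat two cases together:
\begin{enumerate}
\item $(X_k)$ is adapted to an increasing filtration $(\F_k)_{k\ge0}$, and $\E^{s,t}=\E(\cdot\,|\F_s)$;
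\item $(X_k)$ is adapted to a decreasing filtration $(\mathcal E_k)_{k\ge1}$, and $\E^{s,t}=\E(\cdot\,|\mathcal E_{t+1})$.
\end{enumerate}
\end{notation}

\begin{definition}[VASIP]
A sequence $(X_k)$ in $\R^d$ satisfies the VASIP with covariances $(\Sigma_k)$ and error $O(r_n)$ if, on an extension of the probability space, there are independent $G_k\sim N(0,\Sigma_k)$ with $\sum_{k\le n}(X_k-G_k)=O(r_n)$ almost surely.
\end{definition}

\begin{theorem}[Non-stationary sequences]\label{thm:seq}
Let $1\le K_1\le K_2\le\cdots$. Suppose that for all $0\le s<t$, almost surely,
\begin{align}
|X_t|&\le K_t,\tag{B0}\label{B0}\\
|\E^{s,t}S_{s,t}|&\le K_t,\tag{B1}\label{B1}\\
|\E^{s,t}(S_{s,t}S_{s,t}^T)-\Gamma(s,t)|&\le K_t\sqrt{t-s}+K_t^2.\tag{B2}\label{B2}
\end{align}
Then $(X_k)$ satisfies the VASIP with covariances $(\Sigma_k)$ and error $O(K_{2n}\log^6n)$.
\end{theorem}

\begin{theorem}[Martingales]\label{thm:mart}
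Suppose that $\sup_k\|X_k\|_\infty<\infty$, and that $\E^{k-1,k}X_k=0$ and $\E^{k-1,k}(X_kX_k^T)=I$ for all $k$. Then $(X_k)$ satisfies the VASIP with covariances $I$ and error $O(\log n)$.
\end{theorem}

\begin{theorem}[Frozen random dynamical systems]\label{thm:frozen}
In the setting of Definition \ref{def:frozen} there are non-random constants $\sigma>0$ and $A<\infty$ with the following property. For almost every $\omega$ and every starting site $x\in\Cl$, the process $(z_n)$ can be coupled with a standard Brownian motion $B$ in $\R^d$ so that
\[
z_n=\sigma B_n+O(\log^An)\quad\text{almost surely.}
\]
For every large $n$ there is also a coupling under which $\max_{k\le n}|z_k-x-\sigma B_k|$ has mean at most $\log^An$.
\end{theorem}

\begin{remark}
A process with bounded steps cannot be within $o(\log n)$ of a nondegenerate Brownian motion. Indeed, by the Erd\H os--R\'enyi law, before time $n$ the Brownian motion travels a distance of order $\sqrt\epsilon\log n$ during some interval of length $\epsilon\log n$. So Theorem \ref{thm:mart} is optimal, and in Theorem \ref{thm:frozen} only the exponent $A$ can be improved. We do not know whether $A=1$ is possible.
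\end{remark}

\section{Applications}\label{sec:three}

\begin{corollary}[Polynomially mixing non-stationary systems]\label{cor:seq}
Let $T_k$ be measurable self-maps of a probability space $(X,\mathcal B,\mu)$. Put $T^k=T_k\circ\dots\circ T_1$ and $\mathcal E_k=(T^k)^{-1}\mathcal B$. Let $X_k=\phi_k\circ T^k$ be centred and uniformly bounded. Suppose that for some $\alpha\in(0,1/2)$ and all $i\le j$, $n\ge1$,
\begin{equation}\label{eq:decay}
\|\E(X_i|\mathcal E_{i+n})\|_\infty+\|\E(X_iX_j^T|\mathcal E_{j+n})-\E(X_iX_j^T)\|_\infty\le Cn^{1-1/\alpha}.
\end{equation}
Suppose also that, for some $c>0$, $\Cov S_{s,t}\ge c(t-s)I$ whenever $t-s$ is large enough. Then $(X_k)$ satisfies the VASIP with $\Gamma(0,n)=\Cov S_{0,n}+O(1)$. The error is $O(\log^6n)$ if $\alpha\le2/5$, and $O(n^{5/2-1/\alpha}\log^6n)$ otherwise.
\end{corollary}

\begin{remark}
Condition \eqref{eq:decay} is the $L^\infty$ form of the decay conditions of \cite{Su}, which are stated in $L^1$. It is a stronger assumption, and the corollary does not cover the intermittent maps treated there.
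\end{remark}

\begin{corollary}[Random walks in continuous time]\label{cor:ct}
In the setting of Definition \ref{def:frozen}, let $(Z_t)$ jump from $x$ to $y$ at rate $a(x,y)$, or at rate $a(x,y)/\sum_{y'}a(x,y')$. There is a non-random $\sigma'>0$ such that, for almost every $\omega$ and every starting site in $\Cl$, there is a coupling with $Z_t=\sigma'B_t+O(\log^At)$ almost surely.
\end{corollary}

\section{A Purely Probabilistic Theorem}\label{sec:four}

\begin{theorem}\label{thm:prob}
Let $n\ge3$ and $K\ge1$. Let $X_1,\dots,X_n$ be adapted to an increasing filtration and satisfy \eqref{B0}--\eqref{B2} for $0\le s<t\le n$, with $K_t=K$. Let $\zeta$ be an $\F_0$-measurable element of a Polish space. On an extension of the probability space there are independent $G_k\sim N(0,\Sigma_k)$, jointly independent of $\zeta$, such that
\[
\PP\Big(\max_{k\le n}\Big|\sum_{i\le k}(X_i-G_i)\Big|>CK\log^{9/2}n\Big)\le Cn^{-2},
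\]
where $C$ depends only on $d$ and $\Lambda$.
\end{theorem}

In this section all constants depend only on $d$ and $\Lambda$. We put $L=\log n$, and call an event \emph{negligible} if its probability is at most $CLn^{-10}$. We shall discard $O(n^2)$ such events.

The hypotheses survive conditioning on a smaller $\sigma$-algebra, so we may take $\F_t=\sigma(\zeta,X_1,\dots,X_t)$. Write $\E_t=\E(\cdot\,|\F_t)$ and
\[
M_t=\E_tS_{0,n}-\E_0S_{0,n},\qquad \xi_t=M_t-M_{t-1}.
\]
By \eqref{B1}, $|M_t-M_s-S_{s,t}|\le2K$, so it is enough to approximate the martingale $M$. For $k>n$ let $\xi_k$ consist of new independent random signs, and let $\Sigma_k=I$. Put
\[
V(s,t)=\E_s\sum_{s<k\le t}\xi_k\xi_k^T=\E_s\big[(M_t-M_s)(M_t-M_s)^T\big].
\]
Condition \eqref{B2} gives $\E_s|S_{s,t}|^2\le C(t-s+K^2)$, and hence
\begin{equation}\label{eq:V}
|\xi_t|\le CK,\qquad |V(s,t)-\Gamma(s,t)|\le C(K\sqrt{t-s}+K^2).
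\end{equation}

\subsection{Several Inequalities}

The first lemma is Khasminskii's.

\begin{lemma}\label{lem:khas}
Let $(w_t)$ be a finite adapted sequence with $w_t\ge0$ and $\E_s\sum_{t\ge s}w_t\le\beta$ for all $s$. Then $\E(\sum w_t)^p\le p!\,\beta^p$ for integers $p\ge1$, and $\PP(\sum w_t>x)\le2e^{-x/(2\beta)}$. The same bounds hold conditionally on any $\sigma$-algebra of the filtration preceding the first term.
\end{lemma}
\begin{proof}
Use $(\sum w_t)^p\le p!\sum_{t_1\le\dots\le t_p}w_{t_1}\cdots w_{t_p}$ and condition successively, starting with the sum over $t_p$. Summing the exponential series gives the tail bound.
\end{proof}

\begin{lemma}\label{lem:qv}
Let $0\le s<t\le n$ and $Q(s,t)=\sum_{s<k\le t}\xi_k\xi_k^T-\Gamma(s,t)$. Then
\[
\E_s|Q(s,t)|^2\le CK^2(t-s+K^2)L^2.
\]
Moreover, $|M_t-M_s|\le C(\sqrt{t-s}+K)L$ outside a negligible event.
\end{lemma}
\begin{proof}
Let $q(\ell)$ be the largest essential supremum of $(\E_s|Q(s,t)|^2)^{1/2}$ over $t-s\le\ell$. Lemma \ref{lem:khas} with $w_k=|\xi_k|^2$ gives $q(\lceil K^2\rceil)\le CK^2$. For $s<r<t$, the terms $Q(s,r)$ and $Q(r,t)-\E_rQ(r,t)$ are orthogonal, and $\E_rQ(r,t)$ is bounded by \eqref{eq:V}. Therefore
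\[
q(2\ell)\le\sqrt2\,q(\ell)+CK\sqrt\ell\qquad(\ell\ge K^2).
\]
Iterating this proves the first claim.

By Lemma \ref{lem:khas}, $\sum_{s<k\le t}\E_{k-1}|\xi_k|^2\le C(t-s+K^2)L$ outside a negligible event. Freedman's inequality \cite{Fr}, applied to each coordinate, now gives the second claim.
\end{proof}

Let $\gamma$ be the standard Gaussian measure on $\R^d$.

\begin{lemma}[A coupling criterion]\label{lem:transport}
Let $\nu=f\gamma$ be a probability measure with $|f-1|\le\epsilon$ on a ball $D$, where $\epsilon$ is below a small absolute constant. There is a coupling of $U\sim\gamma$ and $U'\sim\nu$ with
\[
\PP(|U-U'|>C\epsilon)\le\delta:=\nu(D^c)+\gamma(D^c).
\]
\end{lemma}
\begin{proof}
For a Borel set $F$, comparing the two measures on $F$ and on $F^c$ gives
\[
\nu(F)\le\gamma(F)+\epsilon\min\{\gamma(F),1-\gamma(F)\}+\delta.
\]
By the Gaussian isoperimetric inequality, the sum of the first two terms is at most the $\gamma$-measure of the $C\epsilon$-neighbourhood of $F$. Strassen's theorem \cite{St} gives the coupling.
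\end{proof}

The admissible couplings form a compact set, whose graph over $(\nu,\epsilon,\delta)$ is closed. We may therefore select one measurably in these parameters.

\begin{lemma}\label{lem:density}
Let $m\in\R^d$, let $F_0,\dots,F_r$ be symmetric matrices, and let $\rho$ be the density of
\[
N(m,I+F_0-mm^T)\otimes N(0,I+F_1)\otimes\dots\otimes N(0,I+F_r)
\]
with respect to $\gamma^{\otimes(r+1)}$. Let $R\ge1$, and suppose that $\eta=R|m|$ and $\theta=R^2\sum_i|F_i|$ are below a small constant. If $|x_i|\le R$ for all $i$, then
\[
\rho(x)=1+m\cdot x_0+\tfrac12\sum_i(x_i^TF_ix_i-\tr F_i)+O(\eta^3+\eta\theta+\theta^2),
\]
uniformly in $r$.
\end{lemma}
\begin{proof}
Expand $\log\det(I+F)$ and $(I+F)^{-1}$ to first order in each factor. The two terms $\pm|m|^2/2$ cancel, and
\[
\log\rho(x)=m\cdot x_0-\tfrac12(m\cdot x_0)^2+\tfrac12\sum_i(x_i^TF_ix_i-\tr F_i)+O(\eta^3+\eta\theta+\theta^2).
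\]
The term $(m\cdot x_0)^2/2$ cancels when we exponentiate.
\end{proof}

\subsection{Proof of Theorem \ref{thm:prob}}

\subsubsection*{Introduction of the skeletons}

Let $R=C_1\sqrt L$. The constant $C_1$ is so large that each Gaussian vector below with mean and covariance $O(1)$ has norm at most $R$ outside a negligible event. Let $\ell_0=2^{j_0}$ be the least power of $2$ above $C_2K^2L^3$, where $C_2$ is large compared with $C_1$. Let $J>j_0$ be minimal with $2^J>n$; then $J-j_0\le CL$. Multiples of $\ell_0$ are called grid points. For $0\le t\le n$ set
\[
b_j(t)=2^j\big(\lfloor t/2^j\rfloor+2\big),\qquad \Sk_t=\{b_j(t):j_0\le j\le J\}.
\]
Thus $2^j<b_j(t)-t\le2^{j+1}$ and $b_{j+1}(t)-b_j(t)\in\{2^j,2^{j+1}\}$.

If $t+1$ is not a grid point, then $\Sk_{t+1}=\Sk_t$. If $t+1$ is an odd multiple of $2^j$ with $j\ge j_0$, then $\Sk_{t+1}$ is obtained from $\Sk_t$ by adding the midpoint of
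\begin{equation}\label{eq:split}
[b_j(t),b_{j+1}(t)]=[t+1+2^j,\;t+1+3\cdot2^j]
\end{equation}
and removing the first point $b_{j_0}(t)=t+1+\ell_0$.

\subsubsection*{Gaussian forecasts}

Let $W$ have independent increments with laws $N(0,\Sigma_k)$. Its bridge between the values $H(b)$ and $H(b')$ is
\[
H(k)=H(b)+\Gamma(b,k)\Gamma(b,b')^{-1}\big(H(b')-H(b)\big)+\beta(k),\qquad b\le k\le b',
\]
where the Gaussian noise $\beta$ is independent of the end values. If we move the end values by at most $\delta$ and keep $\beta$, the bridge moves by at most $C\delta$. All bridges below are moved in this way.

Let $\Sk$ be a finite set of grid points larger than $t$. We define an $\F_t$-measurable law $\Pi_t(\Sk)$ of a path $H$ on the grid points of $[\min\Sk,\max\Sk]$. On $\Sk$ the path is Gaussian with independent increments, and $H(b)$ has mean $M_t$ and covariance $V(t,b)$. Between consecutive points of $\Sk$ it is filled in by independent bridges of $W$.

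The increment over consecutive points $b<b'$ has covariance $\E_tV(b,b')$. We only use intervals whose length is comparable to some $2^j\ge\ell_0$. By \eqref{eq:V}, the covariance of such an increment is within $CK2^{j/2}$ of the corresponding $\Gamma$, and its eigenvalues are comparable to $2^j$.

We shall construct paths $H_0,\dots,H_n$ and a copy of $(\zeta,X_1,\dots,X_n)$ such that $H_t$ has conditional law $\Pi_t(\Sk_t)$ given $\F_t$.

Start with $\zeta$ and an independent $W$. Write the increments of $W$ along $\{0\}\cup\Sk_0$ as $\Gamma(b,b')^{1/2}g$, and replace them by $(\E_0V(b,b'))^{1/2}g$. This defines $H_0$. The two square roots differ by $O(K)$. Hence, outside a negligible event,
\begin{equation}\label{eq:start}
\max_k|H_0(k)-W_k|\le CKRL.
\end{equation}
The passage from $t$ to $t+1$ consists of the next two steps.

\subsubsection*{Revealing one increment}

Condition on $\F_t$. We couple $\Pi_t(\Sk_t)$ with the mixture obtained by first drawing $X_{t+1}$ and then drawing a path from $\Pi_{t+1}(\Sk_t)$. Write
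\[
b_j=b_j(t),\quad V_j=V(t,b_j),\quad Y_j=H(b_j)-M_t,\quad \xi=\xi_{t+1},
\]
\[
D_j=D_j(t)=\xi\xi^T+V(t+1,b_j)-V(t,b_j).
\]
Then $\E_tD_j=0$, and $|D_j|\le CK2^{j/2}$ by \eqref{eq:V}.

Under $\Pi_t(\Sk_t)$, the vectors $Y_J$ and $Y_j-V_jV_{j+1}^{-1}Y_{j+1}$, $j<J$, are independent. Their covariances are
\[
P_J=V_J,\qquad P_j=\big(V_j^{-1}+(V_{j+1}-V_j)^{-1}\big)^{-1},
\]
and $P_j$ has eigenvalues comparable to $2^j$. Let $U_j$ be the $j$-th of these vectors multiplied by $P_j^{-1/2}$. We use the same linear coordinates for the mixture. They satisfy
\begin{equation}\label{eq:YU}
Y_j=\sum_{i\ge j}V_jV_i^{-1}P_i^{1/2}U_i,\qquad |V_jV_i^{-1}P_i^{1/2}|\le C2^{j-i/2}.
\end{equation}
In particular, $(U_i)_{i\ge j}$ and $(Y_i)_{i\ge j}$ determine each other. If $|U_i|\le R$ for all $i\ge j$, then $|Y_i|\le CR2^{i/2}$ for all $i\ge j$.

Let $f_j$ be the density of $(U_i)_{i\ge j}$ under the mixture, relative to the standard Gaussian law, and let $f_{J+1}=1$. To compute it, pass to the coordinates
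\[
x_0=V_j^{-1/2}Y_j,\qquad x_{i-j}=(V_i-V_{i-1})^{-1/2}(Y_i-Y_{i-1})\quad(j<i\le J).
\]
Given $X_{t+1}$, their law is that of Lemma \ref{lem:density}, with $m=V_j^{-1/2}\xi$ and
\[
F_0=V_j^{-1/2}D_jV_j^{-1/2},\qquad F_{i-j}=(V_i-V_{i-1})^{-1/2}(D_i-D_{i-1})(V_i-V_{i-1})^{-1/2}.
\]
Put
\[
\eta_j=R2^{-j/2}|\xi|,\qquad\theta_j=R^2\sum_{i\ge j}2^{-i}|D_i|,\qquad
\epsilon_j(t)=\E_t(\eta_j^3+\eta_j\theta_j+\theta_j^2).
\]
These quantities decrease with $j$, and they are small because $C_2$ is large. Since $\E_tm=0$ and $\E_tF_i=0$, the linear terms in Lemma \ref{lem:density} average to zero. Therefore
\[
|f_j-1|\le C\epsilon_j\quad\text{and}\quad|f_j/f_{j+1}-1|\le C\epsilon_j
\qquad\text{when }\max_{i\ge j}|U_i|\le R.
\]

The ratio $f_j/f_{j+1}$ is the conditional density of the $j$-th coordinate given the coarser ones. We draw pairs $(U_j,U_j')$ for $j=J,J-1,\dots,j_0$, where $U_j$ has conditional law $\gamma$ and $U'_j$ has the conditional law prescribed by the mixture. We use Lemma \ref{lem:transport} as long as the coordinates $U'_i$ already drawn have norm at most $R$, and the independent coupling otherwise. Then $U$ is standard Gaussian and $U'$ has the law of the mixture.

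Given $X_{t+1}$, each coordinate of the mixture is Gaussian with mean and covariance $O(1)$. Hence, outside a negligible event, $|U_j-U'_j|\le C\epsilon_j$ for all $j$.

Apply this coupling, as a transition kernel, to the values of $H_t$ on $\Sk_t$. Keep the bridge noises, and draw $X_{t+1}$ from its conditional law given $\F_t$ and $U'$. Then $X_{t+1}$ has the correct law given $\F_t$, and the new path has law $\Pi_{t+1}(\Sk_t)$ given $\F_{t+1}$.

By \eqref{eq:YU}, a grid point $k\in[b_j,b_{j+1}]$ has moved by at most $C\sum_{i\ge j}2^{i/2}\epsilon_i$. Since $k-t\le2^{j+2}$, this is at most $Cw_t(k)$, where
\begin{equation}\label{eq:w}
w_t(k)=\sum_{j=j_0}^J\mathbf 1_{\{0<k-t\le2^{j+2}\}}\,2^{j/2}\epsilon_j(t).
\end{equation}

\subsubsection*{Refining the skeleton}

This step is needed only when $t+1$ is a grid point. Let $[b,b']$ be the interval \eqref{eq:split}, and let $c$ be its midpoint. The laws $\Pi_{t+1}(\Sk_t)$ and $\Pi_{t+1}(\Sk_t\cup\{c\})$ differ only in the conditional law of $H(c)$ given the values on $\Sk_t$. In both cases $H(c)-H(b)$ has conditional law
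\[
N\big(A_1(A_1+A_2)^{-1}(H(b')-H(b)),\;(A_1^{-1}+A_2^{-1})^{-1}\big).
\]
Here $(A_1,A_2)$ equals $(\Gamma(b,c),\Gamma(c,b'))$ in the first case, and $(\E_{t+1}V(b,c),\E_{t+1}V(c,b'))$ in the second.

The two means differ by at most $CK2^{-j/2}|H(b')-H(b)|$, and the square roots of the covariances by at most $CK$. We use the same standard Gaussian vector for both laws. Outside a negligible event this moves the path by at most $CKR$, and only inside $(b,b')$. Finally we discard the value at $t+1+\ell_0$. What remains is $H_{t+1}$.

For fixed $j$ the intervals \eqref{eq:split} have disjoint interiors. So all refinements together move a given grid point by at most $CKRL$.

\subsubsection*{Summation of the errors}

It remains to bound $\sum_tw_t(k)$. Let $\lambda=RKL2^{-j/2}$. Then $\lambda\le1$ and $\eta_j\le C\lambda$, so
\[
\eta_j^3+\eta_j\theta_j+\theta_j^2\le C(\lambda\eta_j^2+\theta_j^2/\lambda).
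\]
That is,
\begin{equation}\label{eq:eps}
2^{j/2}\epsilon_j(t)\le CR^3\Big[KL\,2^{-j}\,\E_t|\xi_{t+1}|^2+\frac{2^j}{KL}\,\E_t\Big(\sum_{i\ge j}2^{-i}|D_i(t)|\Big)^2\Big].
\end{equation}
Fix $s$, and let $t$ run over an interval in $[s,n)$ of length at most $2^{j+2}$. By \eqref{eq:V},
\[
\E_s\sum_t|\xi_{t+1}|^2\le C2^j.
\]
For $i\ge j$ this interval splits into at most five pieces $[t_1,t_2)$ on which $b_i(t)$ has a constant value $b$. On such a piece the $D_i(t)$ are martingale differences, and their sum is
\[
\sum_{t_1<l\le t_2}\xi_l\xi_l^T+V(t_2,b)-V(t_1,b)=Q(t_1,t_2)+O(K2^{i/2}).
\]
Lemma \ref{lem:qv} gives $\E_s\sum_t|D_i(t)|^2\le CK^22^iL^2$. By Minkowski's inequality,
\[
\E_s\sum_t\Big(\sum_{i\ge j}2^{-i}|D_i(t)|\Big)^2\le CK^2L^22^{-j}.
\]
By \eqref{eq:eps}, each scale $j$ in \eqref{eq:w} thus contributes at most $CR^3KL$ to $\E_s\sum_{t\ge s}w_t(k)$. The total is at most $CR^3KL^2\le CKL^{7/2}$. Lemma \ref{lem:khas} shows that $\sum_tw_t(k)\le CKL^{9/2}$ outside a negligible event.

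Let $k\in[2\ell_0,n]$ be a grid point. It is discarded at time $k-\ell_0$. By \eqref{eq:start} and the bounds above, its last value is within $CKL^{9/2}$ of $W_k$. Given $\F_{k-\ell_0}$, this value has law $N(M_{k-\ell_0},V(k-\ell_0,k))$, so it is also within $CR\sqrt{\ell_0}$ of $M_{k-\ell_0}$. Finally, by Lemma \ref{lem:qv} and Gaussian tails, $M$ and $W$ vary by at most $C\sqrt{\ell_0}\,L\le CKL^{5/2}$ on intervals of length $2\ell_0$. All these bounds hold outside negligible events. Hence
\[
\PP\big(\max_{k\le n}|M_k-W_k|>CKL^{9/2}\big)\le Cn^{-2}.
\]

Take $G_k=W_k-W_{k-1}$. By the transfer theorem \cite[Theorem 6.10]{Ka}, $(G_k)$ can be realized as a function of the original $(\zeta,X_1,\dots,X_n)$ and one independent uniform variable. \qed

\section{Proofs of Theorems \ref{thm:seq} and \ref{thm:mart}}\label{sec:five}

\begin{proof}[Proof of Theorem \ref{thm:seq}]
Apply Theorem \ref{thm:prob} to each block $(2^m,2^{m+1}]$, $m\ge2$, with $K=K_{2^{m+1}}$ and with a new independent uniform variable.

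In the increasing case let $\zeta=(X_k)_{k\le2^m}$. The Gaussian vectors of block $m$ are independent of $\zeta$ together with the earlier uniform variables. They are therefore independent of all earlier Gaussian vectors. In the decreasing case read the block backwards and let $\zeta=(X_k)_{k>2^{m+1}}$. The Gaussian vectors of block $m$ are then independent of all later ones.

In both cases the blocks are mutually independent. We add independent $G_1,\dots,G_4$. By the Borel--Cantelli lemma, the error at a time $n\in(2^m,2^{m+1}]$ is $O(K_{2n}\sum_{i\le m}i^{9/2})$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mart}]
Here constants depend on $d$ and $\sup_k\|X_k\|_\infty$. Consider $n\ge3$ terms, with $\F_t=\sigma(\zeta,X_1,\dots,X_t)$, $M_t=S_{0,t}$ and $L=\log n$. We construct a Brownian motion $B$, independent of $\zeta$, with
\begin{equation}\label{eq:sharp}
\PP\big(\max_{k\le n}|M_k-B(k)|>CL\big)\le Cn^{-2}.
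\end{equation}
The preceding proof, with the blocks $(2^{2^m},2^{2^{m+1}}]$, then gives the theorem.

\emph{One step.} We use the innovation theorem \cite[Chapter 7]{LS}. Let $\eta$ be bounded or Gaussian, let $W$ be an independent Brownian motion, and let $Z_u=u\eta+W_u$. Then $Z_u-\int_0^um(v,Z_v)\,dv$ is a Brownian motion, where
\[
m(u,z)=\frac{\E\big(\eta\,e^{z\cdot\eta-u|\eta|^2/2}\big)}{\E\,e^{z\cdot\eta-u|\eta|^2/2}}.
\]
For a standard Gaussian $\eta$ this is $z/(1+u)$.

We construct paths $H_t$ on $[t,\infty)$ such that, given $\F_t$, the path $H_t$ is a Brownian motion started at $M_t$. Let $H_0=B$. Given $H_t$, set
\[
Z_u=u\big(H_t(t+1+1/u)-M_t\big).
\]
By time inversion, $Z$ has the above form with a standard Gaussian $\eta$. Hence $\widetilde W_u=Z_u-\int_0^uZ_v(1+v)^{-1}dv$ is a Brownian motion.

Now let $m$ correspond to the conditional law of $X_{t+1}$ given $\F_t$. Its derivatives are cumulants of bounded variables, so $\nabla_zm$, $\nabla_z^2m$ and $\partial_um$ are bounded. Also $m(0,0)=0$ and $\nabla_zm(0,0)=I$. Thus
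\[
|m(u,z)-z/(1+u)|\le C(u+|z|^2)\qquad(u\le1).
\]
Solve $dZ'_u=m(u,Z'_u)\,du+d\widetilde W_u$ with $Z'_0=0$. By uniqueness in law, $X_{t+1}:=\lim_{u\to\infty}Z'_u/u$ has the required conditional law, and $Z'_u-uX_{t+1}$ is an independent Brownian motion. So we may define
\[
H_{t+1}(t+1+\ell)=M_t+\ell Z'_{1/\ell}.
\]
Gronwall's inequality gives $|Z'_u-Z_u|\le C\int_0^u(v+|Z_v|^2)\,dv$ for $u\le1$. Equivalently, for $\ell\ge1$,
\begin{equation}\label{eq:step}
|H_{t+1}-H_t|(t+1+\ell)\le\frac C\ell+C\ell\int_\ell^\infty|H_t(t+1+r)-H_t(t)|^2\,\frac{dr}{r^4}.
\end{equation}

\emph{A Gaussian estimate.} For an integer $k\ge2$ put
\[
\Xi_k(f)=\sum_t\ell\int_\ell^\infty|f(t+1+r)-f(t)|^2\,\frac{dr}{r^4},
\]
where $\ell=k-t-1$ and the sum is over $0\le t<n$ with $\ell\ge1$. Inserting $f(k)$ and using Hardy's inequalities, we get
\[
\Xi_k(f)\le C\sum_t\frac{|f(k)-f(t)|^2}{(k-t)^2}+C\int_0^\infty\frac{|f(k+y)-f(k)|^2}{y^2}\,dy\le C\int|f'|^2.
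\]
So $\Xi_k(B)$ is a nonnegative Gaussian quadratic form with norm at most $C$. Its trace is at most $C\sum_t1/\ell\le CL$. For $k>2n$ the trace, and hence the norm, is at most $Cn/k$.

A form $\Xi$ with trace $\tau$ and norm at most $\beta$ satisfies $\E e^{\Xi/(4\beta)}\le e^{\tau/(2\beta)}$. A union bound now gives $\sup_k\Xi_k(B)\le CL$ with probability at least $1-Cn^{-2}$.

\emph{Summation.} Let $\Theta\ge1$ and $\ell_0=\lceil\Theta L\rceil$; the constants below do not depend on $\Theta$. By Azuma's inequality and Gaussian tails, outside an event of probability $Cn^{-2}$, for all $t\le n$ the oscillations of $M$ and of $H_t$ on $[t,t+\ell_0+1]$ are at most $C\sqrt\Theta L$. Put
\[
\Delta_t=\sup_{s\ge t}|H_t(s)-B(s)|.
\]
Given $s\ge t$, let $t^*=\min\{t,\max(0,\lfloor s\rfloor-\ell_0)\}$. The oscillation bounds give $|H_t(s)-H_{t^*}(s)|\le C\sqrt\Theta L$.

For each $t'<t^*$ use \eqref{eq:step} with $\ell=s-t'-1\ge\ell_0$. The increments of $H_{t'}$ differ from those of $B$ by at most $2\Delta_{t'}$. After summing over $t'$, the Brownian part is at most $C\Xi_{\lfloor s\rfloor}(B)$. We obtain
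\[
\Delta_t\le C_0\sqrt\Theta L+\frac{C_0}{\Theta L}\max_{t'<t}\Delta_{t'}^2,\qquad\Delta_0=0.
\]
Choose $\sqrt\Theta\ge4C_0^2$. By induction, $\Delta_t\le2C_0\sqrt\Theta L$ for all $t\le n$. Since $H_t(t)=M_t$, this proves \eqref{eq:sharp}.
\end{proof}

\section{Proof of Theorem \ref{thm:frozen}}\label{sec:six}

We verify \eqref{B0}--\eqref{B2} with a polylogarithmic $K_t$. In this section $\PP$ and $\E$ refer to the environment, and $E_x$ to the chain started at $x$. Constants depend on $d$ and on the law of the conductances. We use the following known results.

\begin{enumerate}
\item[(P1)] (Dario \cite[Theorem 1]{Da}.) Almost surely there is $\Phi:\Cl\to\R^d$ with
\[
\sum_ya(x,y)(\Phi(y)-\Phi(x))=0\qquad(x\in\Cl),
\]
and for some $s>0$ the corrector $\chi(x)=\Phi(x)-x$ satisfies
\[
\PP\big(x,y\in\Cl,\ |\chi(x)-\chi(y)|>u\log(2+|x-y|)\big)\le Ce^{-cu^s}\qquad(u>0).
\]
\item[(P2)] (See \cite{Gr,AP,GM}.) Each of the following events has probability at most $Ce^{-cr}$: the open cluster of $x$ is finite and has diameter at least $r$; the distance from $x$ to $\Cl$ is at least $r$; two given sites with $|x-y|\le cr$ lie in $\Cl$ but are not joined by an open path of length at most $r$. Also, with probability tending to $1$, a cube of side $r$ has $cr^{d-1}$ edge-disjoint open left--right crossings.
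\end{enumerate}

Let $N$ be a large power of $2$, and put
\[
\Q=[-N/2,N/2)^d\cap\Z^d,\qquad\Q'=[-N,N)^d\cap\Z^d.
\]
A \emph{cube} will be $\Q$ or a set obtained from it by repeated bisection, down to single sites. We write $\tO(f)$ for a quantity bounded by $f$ times a fixed power of $\log N$. An event is \emph{likely} if its complement has probability $O(N^{-q})$ for every $q$.

Extend $\Phi$ to each finite cluster as a constant, equal to one of the sites of that cluster. The equation in (P1) then holds on all of $\Z^d$. Let $x^*$ be a site of $\Cl$ nearest to $x$. By (P1) and (P2), the following statements are likely.
\begin{enumerate}
\item[(a)] Finite clusters meeting $\Q'$ have diameter less than $\log^2N$.
\item[(b)] After a constant is added to $\Phi|_\Cl$, we have $\Phi(x)-x=\tO(1)$ on $\Q'$.
\item[(c)] For $x\in\Q$ we have $x^*-x=\tO(1)$. For neighbours $x,y\in\Q$, the sites $x^*$ and $y^*$ are joined by an open path of length $\tO(1)$.
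\end{enumerate}
Fix a unit vector $e$, and put
\[
\varphi=e\cdot\Phi,\qquad g(x)=\sum_ya(x,y)(\varphi(y)-\varphi(x))^2.
\]
The function $g$ vanishes off $\Cl$, and by (b) it is $\tO(1)$ on $\Q$.

\begin{lemma}\label{lem:box}
There is $\sigma>0$, independent of $e$ and $N$, such that $h=g-\sigma^2\pi\mathbf 1_\Cl$ has the following property. It is likely that $\sum_{x\in\square}h(x)=\tO(r^{d-1})$ for every cube $\square$, where $r$ is its side.
\end{lemma}
\begin{proof}
Let
\[
\mathcal D_\square(w)=\sum_{x,y\in\square}a(x,y)(w(y)-w(x))^2,
\]
and let $\nu(\square)$ be its minimum over functions with $w(x)=e\cdot x$ on the boundary sites of $\square$. Then $0\le\nu(\square)\le2r^d$, and $\nu(\square)$ depends only on the edges inside $\square$. We claim that (b) implies
\begin{equation}\label{eq:nu}
\nu(\square)=\sum_{x\in\square}g(x)+\tO(r^{d-1}).
\end{equation}
The sum on the right is $\mathcal D_\square(\varphi)+\tO(r^{d-1})$. For the upper bound, change $\varphi$ to $e\cdot x$ on the boundary sites. For the lower bound, a minimizer $w$ satisfies
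\[
\mathcal D_\square(w)\ge\mathcal D_\square(\varphi)-4\sum_{x\in\square}(w-\varphi)(x)\sum_{y\in\square}a(x,y)(\varphi(y)-\varphi(x)).
\]
The inner sum vanishes at interior sites, and each boundary site contributes $\tO(1)$. This proves \eqref{eq:nu}.

For $r\ge2$ let $\delta(\square)$ be $\nu(\square)$ minus the sum of $\nu$ over the $2^d$ subcubes of side $r/2$. It is always $O(r^d)$, and by \eqref{eq:nu} it is likely to be $\tO(r^{d-1})$. Taking $N=r$, we get $|\E\delta(\square)|\le Cr^{d-1}\log^Cr$. Summing over dyadic scales shows that $r^{-d}\E\nu(\square)$ has a limit $\bar a$, and that
\[
\E\nu(\square)=\bar ar^d+\tO(r^{d-1})\qquad(r\le N).
\]
As a function of $e$, $\E\nu(\square)$ is a quadratic form with the symmetries of the cube. So $\bar a$ does not depend on the unit vector $e$. For the first coordinate vector, an open crossing with $l$ edges has energy at least $a_*(r-1)^2/l$. The crossings in (P2) have total length at most $dr^d$, so the Cauchy--Schwarz inequality gives $\bar a>0$.

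Next, $\nu(\square)$ is the sum of $\delta(\square')$ over all cubes $\square'\subseteq\square$ of side $r'\ge2$. For fixed $r'$ these terms are independent. Truncate them at the level $\tO(r'^{\,d-1})$, which changes their means by $O(N^{-q})$ for every $q$. By Hoeffding's inequality, their centred sum is likely to be
\[
\tO\big(r'^{\,d-1}(r/r')^{d/2}\big)=\tO(r^{d-1}).
\]
This is where $d\ge2$ is used. Summing over $r'$ and using \eqref{eq:nu}, we find that $\sum_\square g=\bar ar^d+\tO(r^{d-1})$ is likely.

Finally, let $\bar\pi=\E(\pi(0)\mathbf 1_{0\in\Cl})$. Under (a), a site of $\Q$ lies in $\Cl$ exactly when an open path leads from it to distance $\log^2N$. The latter events have range of dependence $\tO(1)$. Hoeffding's inequality on each of $\tO(1)$ sublattices shows that $\sum_\square\pi\mathbf 1_\Cl=\bar\pi r^d+\tO(r^{d/2})$ is likely. Take $\sigma^2=\bar a/\bar\pi$.
\end{proof}

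From now on assume (a)--(c) and the conclusion of Lemma \ref{lem:box}.

\begin{lemma}\label{lem:dual}
For every nonnegative function $q$ on $\Cl\cap\Q'$,
\[
\sum_{x\in\Cl\cap\Q}h(x)q(x)=\tO\Big(\sum_{x,y\in\Cl\cap\Q'}a(x,y)|q(x)-q(y)|+\frac1N\sum_xq(x)\Big).
\]
\end{lemma}
\begin{proof}
Put $u(x)=q(x^*)$ for $x\in\Q$. Let $u_\square$ be the mean of $u$ on a cube, and let $\square^+$ be the parent of $\square$. The left side equals
\[
\sum_{x\in\Q}h(x)u(x)=u_\Q\sum_\Q h+\sum_{\square\ne\Q}(u_\square-u_{\square^+})\sum_\square h.
\]
By Lemma \ref{lem:box} and (c), the first term is $\tO(N^{-1}\sum q)$. For a cube of side $r$, the $\ell^1$ Poincar\'e inequality gives
\[
|u_\square-u_{\square^+}|\le Cr^{1-d}\sum_{x\sim y\text{ in }\square^+}|u(x)-u(y)|,
\]
where $x\sim y$ denotes neighbours. There are $\log_2N$ scales, so the second term is $\tO(\sum_{x\sim y\text{ in }\Q}|u(x)-u(y)|)$. Expand each difference along the path given by (c). Each open edge is used $\tO(1)$ times and has conductance at least $a_*$.
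\end{proof}

\begin{lemma}\label{lem:mom}
If $x\in\Cl$, $|x|\le N/8$ and $1\le\ell\le N/8$, then
\[
E_x(z_\ell-x)=\tO(1),\qquad E_x\big(e\cdot(z_\ell-x)\big)^2=\sigma^2\ell+\tO(\sqrt\ell).
\]
\end{lemma}
\begin{proof}
The chain stays in $\Q$ up to time $\ell$, and $\Phi(z_k)$ is a martingale. So (b) gives the first estimate. It also reduces the second to the same estimate for $\varphi(z_\ell)-\varphi(x)$.

Let $P$ be the kernel on $\Cl\cap\Q'$ obtained from $p$ by suppressing jumps out of $\Q'$, and let $\psi=h\mathbf 1_\Q/\pi$. Then
\[
E_x\big(\varphi(z_\ell)-\varphi(x)\big)^2-\sigma^2\ell=\sum_{k<\ell}P^k\psi(x).
\]
If $\mathcal N$ is a Poisson variable of mean $\ell$, then $\int_0^\ell e^{t(P-I)}\psi(x)\,dt$ is the mean of $\sum_{k<\mathcal N}P^k\psi(x)$. The integral therefore differs from the sum above by at most $\|\psi\|_\infty\sqrt\ell=\tO(\sqrt\ell)$.

With $q_t(y)=e^{t(P-I)}(x,y)/\pi(y)$, the integral equals $\int_0^\ell\sum_{y\in\Cl\cap\Q}h(y)q_t(y)\,dt$. The entropy $\mathcal H(t)=-\sum_y\pi(y)q_t(y)\log q_t(y)$ lies between $-C$ and $C\log N$. Summing over the component of $x$, we have
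\[
\mathcal H'(t)=\tfrac12\sum_{y,y'}a(y,y')\big(q_t(y)-q_t(y')\big)\log\frac{q_t(y)}{q_t(y')}
\ge\sum_{y,y'}a(y,y')\frac{(q_t(y)-q_t(y'))^2}{q_t(y)+q_t(y')}.
\]
Also $\sum_{y,y'}a(y,y')(q_t(y)+q_t(y'))\le2$. By the Cauchy--Schwarz inequality,
\[
\int_0^\ell\sum_{y,y'}a(y,y')|q_t(y)-q_t(y')|\,dt\le\int_0^\ell\sqrt{2\mathcal H'(t)}\,dt\le C\sqrt{\ell\log N}.
\]
Lemma \ref{lem:dual} now shows that the integral is $\tO(\sqrt\ell+\ell/N)=\tO(\sqrt\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frozen}]
Apply Lemma \ref{lem:mom} to the coordinate vectors $e_i$ and to $(e_i+e_j)/\sqrt2$, $i\ne j$. This determines the whole matrix $E_x[(z_\ell-x)(z_\ell-x)^T]$ up to $\tO(\sqrt\ell)$. By the Borel--Cantelli lemma, for almost every $\omega$ these estimates hold for all large $N$.

Fix such an $\omega$ and a starting site $x$. Given $t$, let $N$ be the least power of $2$ above $8(|x|+t)$. By the Markov property, $X_k=z_k-z_{k-1}$ satisfies \eqref{B0}--\eqref{B2} with
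\[
\Sigma_k=\sigma^2I,\qquad K_t=C_{\omega,x}\log^{A'}(t+2),
\]
where $A'$ is non-random. The constant $C_{\omega,x}$ takes care of small $t$. Theorem \ref{thm:seq} gives the almost sure statement with $A=A'+6$.

The bound on the mean follows from Theorem \ref{thm:prob}. The exceptional event contributes $O(1)$ by the Cauchy--Schwarz inequality, since the steps are bounded.
\end{proof}

\section{Proof of Corollaries}\label{sec:seven}

\begin{proof}[Proof of Corollary \ref{cor:seq}]
Let $\beta=\max(1/2,\,3-1/\alpha)<1$. Since $n^{1-1/\alpha}$ is summable, \eqref{B1} holds with a constant. For $s<i\le j\le t$, we may bound $\E(X_iX_j^T|\mathcal E_{t+1})-\E(X_iX_j^T)$ directly by \eqref{eq:decay}, or after first conditioning on $\mathcal E_j$. The better of the two bounds is
\[
C\max(j-i+1,\;t+1-j)^{1-1/\alpha}.
\]
Summing over $i$ and $j$ gives $\E^{s,t}(S_{s,t}S_{s,t}^T)=\Cov S_{s,t}+O((t-s)^\beta)$. In the same way, $\sigma_t^2=\Cov S_{0,t}$ satisfies
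\[
\sigma_t^2-\sigma_s^2=\Cov S_{s,t}+O((t-s)^\beta).
\]
Fix $m$ so large that $\sigma^2_{s+m}-\sigma_s^2\ge cmI/2$ for all $s$. Put $\Sigma_k=(\sigma^2_{(i+1)m}-\sigma^2_{im})/m$ for $im<k\le(i+1)m$. These matrices are uniformly bounded above and below, and $\Gamma(0,t)=\sigma_t^2+O(1)$. Theorem \ref{thm:seq} applies with $K_t=Ct^{\beta-1/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ct}]
Up to a constant change of speed, $Z_t=z_{\mathcal N_t}$ for one of the two choices of $\pi$, where $\mathcal N$ is an independent Poisson process of rate one. Theorem \ref{thm:frozen} gives $z_{\mathcal N_t}=\sigma B_{\mathcal N_t}+O(\log^At)$.

At integer times, $B_{\mathcal N_t}$ is a sum of centred i.i.d.\ vectors with covariance $I$ and exponential moments. By \cite{Za} it can be coupled with a standard Brownian motion with error $O(\log t)$. The oscillations of both processes on $[t,t+1]$ are almost surely $O(\log t)$.
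\end{proof}

\begin{thebibliography}{CDKM}
\small
\bibitem[AL]{AL} R. Aimino, C. Liverani, Deterministic walks in random environment, \emph{Ann. Probab.} 48 (2020).
\bibitem[AP]{AP} P. Antal, A. Pisztora, On the chemical distance for supercritical Bernoulli percolation, \emph{Ann. Probab.} 24 (1996).
\bibitem[AKM]{AKM} S. Armstrong, T. Kuusi, J.-C. Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.
\bibitem[BDKY]{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin, Disorder, entropy and harmonic functions, \emph{Ann. Probab.} 43 (2015).
\bibitem[BB]{BB} N. Berger, M. Biskup, Quenched invariance principle for simple random walk on percolation clusters, \emph{Probab. Theory Related Fields} 137 (2007).
\bibitem[BLW]{BLW} I. Berkes, W. Liu, W. B. Wu, Koml\'os--Major--Tusn\'ady approximation under dependence, \emph{Ann. Probab.} 42 (2014).
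\bibitem[Bi]{Bi} M. Biskup, Recent progress on the random conductance model, \emph{Probab. Surv.} 8 (2011).
\bibitem[Bo]{Bo} E. Bolthausen, Exact convergence rates in some martingale central limit theorems, \emph{Ann. Probab.} 10 (1982).
\bibitem[CDKM]{CDKM} C. Cuny, J. Dedecker, A. Korepanov, F. Merlev\`ede, Rates in almost sure invariance principle for quickly mixing dynamical systems, \emph{Stoch. Dyn.} 20 (2020).
\bibitem[CM]{CM} C. Cuny, F. Merlev\`ede, Strong invariance principles with rate for ``reverse'' martingale differences and applications, \emph{J. Theoret. Probab.} 28 (2015).
\bibitem[Da]{Da} P. Dario, Optimal corrector estimates on percolation cluster, \emph{Ann. Appl. Probab.} 31 (2021).
\bibitem[DG]{DG} P. Dario, C. Gu, Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters, \emph{Ann. Probab.} 49 (2021).
\bibitem[DH]{DH} D. Dolgopyat, Y. Hafouta, Rates of convergence in CLT and ASIP for sequences of expanding maps, arXiv:2401.08802.
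\bibitem[Eb]{Eb} E. Eberlein, On strong invariance principles under dependence assumptions, \emph{Ann. Probab.} 14 (1986).
\bibitem[EMZ]{EMZ} R. Eldan, D. Mikulincer, A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding, \emph{Ann. Probab.} 48 (2020).
\bibitem[Fr]{Fr} D. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975).
\bibitem[GM]{GM} O. Garet, R. Marchand, Moderate deviations for the chemical distance in Bernoulli percolation, \emph{ALEA} 7 (2010).
\bibitem[Ga]{Ga} P. Gaspard, Diffusion, effusion, and chaotic scattering: an exactly solvable Liouvillian dynamics, \emph{J. Stat. Phys.} 68 (1992).
\bibitem[Go]{Go} S. Gou\"ezel, Almost sure invariance principle for dynamical systems by spectral methods, \emph{Ann. Probab.} 38 (2010).
\bibitem[Gr]{Gr} G. Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.
\bibitem[GSX]{GSX} C. Gu, Z. Su, R. Xu, Coupling between Brownian motion and random walks on the infinite percolation cluster, preprint, 2024.
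\bibitem[Ka]{Ka} O. Kallenberg, \emph{Foundations of Modern Probability}, 2nd ed., Springer, 2002.
\bibitem[Ki]{Ki} J. Kiefer, On the deviations in the Skorokhod--Strassen approximation scheme, \emph{Z. Wahrsch. Verw. Gebiete} 13 (1969).
\bibitem[KMT]{KMT} J. Koml\'os, P. Major, G. Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF, I and II, \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975) and 34 (1976).
\bibitem[LS]{LS} R. Liptser, A. Shiryaev, \emph{Statistics of Random Processes I}, 2nd ed., Springer, 2001.
\bibitem[MP]{MP} P. Mathieu, A. Piatnitski, Quenched invariance principles for random walks on percolation clusters, \emph{Proc. R. Soc. A} 463 (2007).
\bibitem[MR]{MR} F. Merlev\`ede, E. Rio, Strong approximation for additive functionals of geometrically ergodic Markov chains, \emph{Electron. J. Probab.} 20 (2015).
\bibitem[Sa]{Sa} A. I. Sakhanenko, Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed, \emph{Trudy Inst. Mat. (Novosibirsk)} 3 (1984).
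\bibitem[SS]{SS} V. Sidoravicius, A.-S. Sznitman, Quenched invariance principles for walks on clusters of percolation or among random conductances, \emph{Probab. Theory Related Fields} 129 (2004).
\bibitem[St]{St} V. Strassen, The existence of probability measures with given marginals, \emph{Ann. Math. Statist.} 36 (1965).
\bibitem[Su]{Su} Y. Su, Vector-valued almost sure invariance principles for (non)stationary and random dynamical systems, arXiv:1903.09763.
\bibitem[Za]{Za} A. Yu. Zaitsev, Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments, \emph{ESAIM Probab. Stat.} 2 (1998).
\end{thebibliography}

\end{document}
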